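\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\renewcommand{\pmod}[1]{\,(\mathrm{mod}\,#1)}
\newcommand{\legl}[2]{\left(\frac{#1}{#2}\right)_\ell}
\numberwithin{equation}{section}

\begin{document}

\title{Density one nonvanishing for Gauss sum series and theta coefficients of prime order over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

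\begin{abstract}
Let $\ell$ be an odd prime and let $q\equiv 1\pmod{2\ell}$ be fixed. We prove that the generating series of the order $\ell$ Gauss sums over $\F_q[t]$ is non-zero at its central point for $100\%$ of the square-free shifts. For $\ell=2$ this series is a quadratic Dirichlet $L$--function, so the result extends the density one form of Chowla's conjecture to the metaplectic covers of odd prime degree. We also prove that $100\%$ of the Fourier coefficients of the $\ell$-fold theta function at square-free indices are non-zero, apart from those which the functional equation forces to vanish. The series have no Euler product, and we use neither moments nor Selmer groups. The main tool is an $\ell$-adic version of the Littlewood--Offord inequality, proved with divided powers.
\end{abstract}

\maketitle

\section{Introduction}

Chowla conjectured that quadratic Dirichlet $L$--functions never vanish at $s=1/2$. Over $\Q$, Soundararajan \cite{Sound} proved nonvanishing for at least $7/8$ of the characters $\chi_{8d}$. Over $\F_q[t]$ there are infinitely many exceptions, as shown by Li \cite{Li}, and the expectation is that they have density zero. Bui and Florea \cite{BF} obtained more than $94\%$ of nonvanishing from the one-level density, and Ellenberg, Li and Shusterman \cite{ELS} obtained a proportion which tends to $1$ with $q$. Density one for fixed $q$ was reached recently by $2$-adic methods, by Koymans, Pagano and Shusterman \cite{KPS} for $q\equiv1\pmod 8$ and odd degree, and by Shen \cite{Shen} for every odd $q$.

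For characters of order $\ell\geq3$, David, Florea and Lal\'in \cite{DFL25} proved a positive proportion of nonvanishing over $\F_q[t]$, and Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP} did so over number fields containing the $2\ell$-th roots of unity. The main obstacle in \cite{DFL25} is the generating series of the order $\ell$ Gauss sums. This series goes back to Kubota \cite{Kubota}. It is a Fourier coefficient of an Eisenstein series on the $\ell$-fold cover of $\mathrm{SL}_2$, and its residues are the Fourier coefficients of the $\ell$-fold theta function.

For $\ell=3$, Patterson \cite{Pat77} evaluated the theta coefficients in terms of Gauss sums. For $\ell\geq4$ the Hecke relations do not determine them \cite{KP}. Conjectures for $\ell=4$ and $\ell=6$ were formulated in \cite{EP,CFH}, and no comparable formula is known for primes $\ell\geq5$. Over $\F_q[t]$ the theory was developed by Hoffstein \cite{Hof} and Patterson \cite{Pat07}. Recent work gives mean square estimates in the cubic and quartic cases \cite{dFDH} and upper bounds for sums over primes \cite{Ma}. In this article we ask how often the series and its residues vanish.

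Let $\ell$ be an odd prime and $q\equiv1\pmod{2\ell}$. Write $\cM$ for the set of monic polynomials in $\F_q[t]$, $\cM_d$ for those of degree $d$, and $\cH_d$ for the square-free elements of $\cM_d$. With $G_\ell(r,F)$ the Gauss sum defined in \eqref{gauss}, put
\[
\psi^{(i)}(r,u)=(1-q^\ell u^\ell)^{-1}\sum_{\substack{F\in\cM\\ \deg(F)\equiv i\pmod\ell}}G_\ell(r,F)u^{\deg(F)},\qquad \psi(r,u)=\sum_{i=0}^{\ell-1}\psi^{(i)}(r,u).
\]
These are rational functions, with a functional equation under $u\mapsto 1/(q^2u)$, and the central point is $u=1/q$. For $\ell=2$ and $r$ square-free, the same definition gives $\psi(r,u)=\mathcal{L}(\pm\sqrt q\,u,\chi_r)$, so that $L(1/2,\chi_r)=\psi(r,\pm1/q)$. Our first result is the analogue of the theorems of \cite{KPS,Shen} for every odd prime $\ell$.

\begin{theorem}\label{central}
For $d\geq3$ we have
\[
\frac{\#\{r\in\cH_d:\ \psi(r,1/q)=0\}}{|\cH_d|}\ll\frac1{\sqrt{\log\log d}}.
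\]
The same bound holds with $\psi(r,1/q)$ replaced by $\sum_i c_i\psi^{(i)}(r,1/q)$, for any complex numbers $c_0,\dots,c_{\ell-1}$ which are not all zero. The implied constant depends only on $\ell$.
\end{theorem}

Up to normalization, the Fourier coefficients of the theta function are the numbers
\[
\rho(r,i)=\lim_{u^\ell\to q^{-\ell-1}}(1-q^{\ell+1}u^\ell)\,u^{-i}\psi^{(i)}(r,u),\qquad 0\leq i<\ell .
\]
Given $d$, define $i^*\in\{0,\dots,\ell-1\}$ by $i+i^*\equiv d+1\pmod\ell$. This involution has one fixed point $i_0$. Let $I$ contain one element from each of the other $(\ell-1)/2$ orbits. For $r\in\cM_d$, the functional equation forces $\rho(r,i_0)=0$, and it makes $\rho(r,i^*)$ a fixed non-zero multiple of $\rho(r,i)$ (Lemma \ref{pole}). No further linear relation holds for a positive proportion of $r$.

\begin{theorem}\label{theta}
For $d\geq3$ and $i\neq i_0$ we have
\[
\frac{\#\{r\in\cH_d:\ \rho(r,i)=0\}}{|\cH_d|}\ll\frac1{\sqrt{\log\log d}}.
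\]
The same bound holds with $\rho(r,i)$ replaced by $\sum_{i\in I}c_i\rho(r,i)$, for any complex numbers $c_i$ which are not all zero. The implied constant depends only on $\ell$.
\end{theorem}

This gives the exact order of the bias of the Gauss sums for almost all shifts.

\begin{corollary}\label{bias}
For all $r\in\cH_d$ outside a proportion $O((\log\log d)^{-1/2})$, we have
\[
\Big|\sum_{F\in\cM_m}G_\ell(r,F)\Big|\asymp_r q^{m(1+1/\ell)}
\]
for every $m>d+1$ with $2m\not\equiv d+1\pmod\ell$.
\end{corollary}

The main ingredient is the following inequality. For $a\in\{0,1\}^M$ we write $|a|=a_1+\dots+a_M$.

\begin{theorem}[An $\ell$-adic Littlewood--Offord inequality]\label{LO}
Let $\cO$ be a discrete valuation ring of characteristic zero, with a uniformizer $\lambda$ such that $\ell\cO=\lambda^{\ell-1}\cO$. Let $\Phi\in\cO[X_1,\dots,X_M,Y]$, and suppose that the reduction of $\Phi(0,\dots,0,Y)$ modulo $\lambda$ is a non-zero polynomial of degree $n$. Then
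\[
\#\big\{a\in\{0,1\}^M:\ \Phi(\lambda a_1,\dots,\lambda a_M,|a|)=0\big\}\leq n\binom{M}{\lfloor M/2\rfloor}.
\]
\end{theorem}

The binomial coefficient is the one in the theorem of Erd\H{o}s \cite{Erdos} on linear forms, and it is attained by $\Phi=Y-\lfloor M/2\rfloor$. Nothing is assumed about the terms of $\Phi$ which involve the $X_j$, not even a bound on their degree.

\begin{remark}
Our theorems concern the Gauss sum series. They do not improve the proportions of \cite{DFL25} for the order $\ell$ Dirichlet $L$--functions themselves. We also have no result for composite $\ell$ or over number fields, and the rate of decay is presumably far from the truth.
\end{remark}

\subsection{Main ideas}
Let $\lambda=1-e^{2\pi i/\ell}$. Modulo $\lambda$, an order $\ell$ Gauss sum is a Ramanujan sum, and the numerator $N_r(u)$ of $\psi(r,u)$ becomes
\[
(1-u)\prod_{\pi\mid r}\big(1+u^{\deg(\pi)}\big).
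\]
Congruences of this kind are familiar for the double cover, for instance from the work of Ono and Skinner \cite{OS}. They cannot detect the difference between a value which is zero and one which is only divisible by $\lambda$, so we need information modulo all powers of $\lambda$.

To get it, we let $r$ run through a cube $r_a=r_*\prod_{j\leq M} b_{j,a_j}$, with $a\in\{0,1\}^M$. Such cubes are central to the method of Smith \cite{Smith} and to \cite{KPS,Shen}. The divisibility of iterated differences of twisted values also underlies the horizontal $p$-adic $L$--functions of Kriz and Nordentoft \cite{KN}. In Smith's method, one identifies the leading digit of an iterated difference with an arithmetic symbol, and then proves that the symbol oscillates. We do not identify these digits. Instead, we choose the degrees of the primes in $b_{j,0}$ and $b_{j,1}$ so that every step along the cube multiplies $N_r$ modulo $\lambda$ by the same unipotent element $\gamma$. Twisted multiplicativity then gives an exact formula
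\[
N_{r_a}=\gamma^{|a|}g(\lambda a_1,\dots,\lambda a_M)
\]
in a suitable ring, where $g$ is an unknown polynomial with integral coefficients. This is the situation of Theorem \ref{LO}.

We prove Theorem \ref{LO} by counting the dimension of the space of functions on the zero set, in the spirit of Smolensky \cite{Smol}. The point is that $\lambda^k/k!$ is divisible by $\lambda$ for all $k\geq1$. As a result, a single equation gives one relation modulo $\lambda$ in each degree.

\subsection{Overview of this article}
Section \ref{background} recalls the facts about Gauss sums that we need. In Section \ref{reduction} we reduce the generating series modulo $\lambda$. We prove Theorem \ref{LO} in Section \ref{sectionLO} and apply it to cubes in Section \ref{cubes}. In Section \ref{covering} we pass from cubes to $\cH_d$. Theorems \ref{central} and \ref{theta} and Corollary \ref{bias} are proved in Section \ref{proofs}.

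\section{Background and setting}\label{background}

\subsection{Characters and Gauss sums}
Let $p$ be the characteristic of $\F_q$. By a prime we mean a monic irreducible polynomial, and we put $|F|=q^{\deg(F)}$. Fix an isomorphism $\Omega$ from the $\ell$-th roots of unity in $\F_q$ to those in $\C$. For a prime $\pi\nmid b$, let $\legl b\pi=\Omega(b^{(|\pi|-1)/\ell}\bmod\pi)$, and let $\legl b\pi=0$ if $\pi\mid b$. We extend the symbol multiplicatively in the lower argument. Since $q\equiv1\pmod{2\ell}$, it is symmetric in two monic arguments. Let $\chi(\alpha)=\Omega(\alpha^{(q-1)/\ell})$ for $\alpha\in\F_q^*$, and let
\[
\tau(\chi^k)=\sum_{\alpha\in\F_q^*}\chi^k(\alpha)\,e^{2\pi i\,\mathrm{Tr}_{\F_q/\F_p}(\alpha)/p}.
\]
Thus $\tau(\chi^k)=-1$ if $\ell\mid k$, and $\tau(\chi^k)\tau(\chi^{-k})=q$ otherwise.

For $f\in\F_q((1/t))$ let $e_q(f)=e^{2\pi i\,\mathrm{Tr}_{\F_q/\F_p}(f_1)/p}$, where $f_1$ is the coefficient of $1/t$. For $r,F\in\cM$, define
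\begin{equation}\label{gauss}
G_\ell(r,F)=\sum_{b\pmod F}\legl bF e_q\Big(\frac{rb}F\Big).
\end{equation}
If $(F,F')=1$ and $(b,F)=1$, then by \cite[Section 3]{DFL25},
\begin{equation}\label{twisted}
G_\ell(r,FF')=\legl F{F'}^2G_\ell(r,F)G_\ell(r,F'),\qquad G_\ell(br,F)=\overline{\legl bF}\,G_\ell(r,F).
\end{equation}

We will use Weil's bound \cite{Rosen}: a nonprincipal character $\eta$ modulo $Q$ satisfies
\begin{equation}\label{weil}
\sum_{\deg(\pi)=n}\eta(\pi)\ll\deg(Q)\,\frac{q^{n/2}}n .
\end{equation}

Let $K$ be the cyclotomic field of the $\ell p$-th roots of unity. Except in Section \ref{sectionLO}, $\cO$ is the localization of its ring of integers at a prime above $\ell$. This is a discrete valuation ring with uniformizer $\lambda=1-e^{2\pi i/\ell}$, and $\ell\cO=\lambda^{\ell-1}\cO$. We denote its residue field by $\kk$. We have
\[
q\equiv1\pmod\ell,\qquad \tau(\chi^k)\equiv-1\pmod\lambda .
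\]

\subsection{The generating series}
Let $r\in\cM_d$ and $0\leq i<\ell$. We quote two results of Hoffstein \cite{Hof} and Patterson \cite{Pat07}, in the form given in \cite[Section 4]{DFL25}. First,
\begin{equation}\label{rational}
\psi^{(i)}(r,u)=\frac{u^iP(r,i,u^\ell)}{1-q^{\ell+1}u^\ell},
\end{equation}
where $P(r,i,x)$ is a polynomial in $x$ of degree at most $(d+1-i)/\ell$. Second, let $k_i\in\{0,\dots,\ell-1\}$ be congruent to $d+1-2i$ modulo $\ell$, and put $W_i=\tau(\chi^{-k_i})$, $z=qu$ and $u'=1/(q^2u)$. Then
\begin{equation}\label{FE}
u^iP(r,i,u^\ell)=-z^{d+1}\Big[(q-1)z^{-k_i}\psi^{(i)}(r,u')+W_i(z^{-\ell}-1)\psi^{(i^*)}(r,u')\Big].
\end{equation}

Put $x_0=q^{-\ell}$ and $x_1=q^{-\ell-1}$. By \eqref{rational},
\begin{equation}\label{values}
\psi^{(i)}(r,1/q)=\frac{q^{-i}}{1-q}P(r,i,x_0),\qquad \rho(r,i)=P(r,i,x_1).
\end{equation}

\begin{lemma}\label{pole}
There are constants $\kappa_i\in\cO$, with $\kappa_i\equiv-1\pmod\lambda$ and $\kappa_{i_0}=-1$, such that $\rho(r,i^*)=\kappa_i\,\rho(r,i)$ for all $r\in\cM_d$. In particular, $\rho(r,i_0)=0$.
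\end{lemma}

\begin{proof}
Take $u^\ell=x_1$ in \eqref{FE}. Then $z^{-\ell}=q$, and $u'$ is not a pole of any $\psi^{(i)}$. We obtain
\[
u^i\rho(r,i)=-(q-1)z^{d+1}S_i,\qquad S_i=z^{-k_i}\psi^{(i)}(r,u')+W_i\,\psi^{(i^*)}(r,u').
\]
If $i=i_0$, then $k_i=0$ and $W_i=-1$, so $S_i=0$. Otherwise $k_{i^*}=\ell-k_i$ and $W_iW_{i^*}=q$, which gives $S_{i^*}=W_{i^*}z^{k_i}S_i$. Hence we may take $\kappa_i=W_{i^*}q^{k_i}u^{k_i+i-i^*}$. The exponent of $u$ is a multiple of $\ell$, so $\kappa_i$ is $W_{i^*}$ times an integral power of $q$.
\end{proof}

\section{The generating series modulo $\lambda$}\label{reduction}

By \eqref{rational}, the power series
\begin{equation}\label{numerator}
N_r(u):=\frac{1-q^{\ell+1}u^\ell}{1-q^\ell u^\ell}\sum_{F\in\cM}G_\ell(r,F)u^{\deg(F)}=\sum_{i=0}^{\ell-1}u^iP(r,i,u^\ell)
\end{equation}
belongs to $\cO[u]$. For square-free $b\in\cM$, write
\[
\beta(b)=\prod_{\pi\mid b}\big(1+u^{\deg(\pi)}\big).
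\]

\begin{lemma}\label{congruence}
Let $r\in\cM$ be square-free. Let $\Sigma$ be a set of primes, and let $r_\Sigma$ be the product of the primes of $\Sigma$ which divide $r$. Summing over the $F\in\cM$ with all prime factors in $\Sigma$, we have
\[
\sum_F G_\ell(r,F)u^{\deg(F)}\equiv\beta(r_\Sigma)\prod_{\pi\in\Sigma}\big(1-u^{\deg(\pi)}\big)\pmod\lambda
\]
in $\cO[[u]]$. In particular, $N_r\equiv(1-u)\beta(r)\pmod\lambda$.
\end{lemma}

\begin{proof}
All $\ell$-th roots of unity are congruent to $1$ modulo $\lambda$, and so is $q$. Therefore
\[
G_\ell(r,F)\equiv\sum_{\substack{b\pmod F\\(b,F)=1}}e_q\Big(\frac{rb}F\Big)=\sum_{D\mid(r,F)}|D|\,\mu(F/D)\equiv\sum_{D\mid(r,F)}\mu(F/D)\pmod\lambda .
\]
The first claim follows by summing over $F$. For the second, let $\Sigma$ contain all primes. Then $\prod_\pi(1-u^{\deg(\pi)})=1-qu$, and the fraction in \eqref{numerator} is congruent to $1$.
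\end{proof}

The numbers in \eqref{values} depend only on the image of $N_r$ in the ring
\[
\cA=\cO[u]\big/\big((u^\ell-x_0)(u^\ell-x_1)\big).
\]
This is a free $\cO$-module of rank $2\ell$, and $\cA/\lambda\cA=\kk[u]/(u-1)^{2\ell}$. So $\cA$ is a local ring, and $u^{\ell^2}\equiv1\pmod\lambda$ in $\cA$. The element $u$ is a unit, and so is every $\beta(b)$, because $\ell$ is odd. Let
\[
\gamma=\frac{(1+u)(1+u^{-1})}4=1+\frac{(u-1)^2}{4u}\in\cA .
\]

\begin{lemma}\label{interpolation}
For every $M\geq1$ there is a polynomial $\Gamma\in\cA[Y]$, whose reduction modulo $\lambda$ has degree less than $2\ell$, such that $\Gamma(s)=\gamma^s$ for all integers $0\leq s\leq\max(M,\ell)$.
\end{lemma}

\begin{proof}
By the binomial theorem, the polynomial
\[
\Gamma(Y)=\sum_{k=0}^{\max(M,\ell)}\frac{(\gamma-1)^k}{k!}\,Y(Y-1)\cdots(Y-k+1)
\]
takes the required values. We must show that $(\gamma-1)^k/k!$ lies in $\cA$ for all $k$, and in $\lambda\cA$ for $k\geq2\ell$. This is clear for $k<\ell$, so suppose that $n=\lfloor k/\ell\rfloor\geq1$.

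The ideal $\mathfrak a=((u-1)^\ell,\ell)$ is equal to both $(u^\ell-x_0,\ell)$ and $(u^\ell-x_1,\ell)$. Multiplying these two descriptions gives $\mathfrak a^2\subseteq\ell\mathfrak a$. Hence
\[
(\gamma-1)^k\in\mathfrak a^{2n}\subseteq\ell^{2n-1}\cA .
\]
On the other hand, $v_\ell(k!)=n+v_\ell(n!)\leq n+(n-1)/2$. This is at most $2n-1$, and it is less than $2n-1$ when $n\geq2$.
\end{proof}

We say that an $\cO$-linear map $\Lambda\colon\cA\to\cO$ is \emph{admissible in degree $d$} if
\[
\Lambda(u^m-u^{d+1-m})\not\equiv0\pmod\lambda\quad\text{for some }m\in\Z .
\]

\begin{lemma}\label{span}
Let $r\in\cH_d$ and let $\Lambda$ be admissible in degree $d$. Then $\Lambda(\gamma^sN_r)\not\equiv0\pmod\lambda$ for some $0\leq s<\ell$.
\end{lemma}

\begin{proof}
We work in $\cA/\lambda\cA$. There $(\gamma-1)^\ell=0$, so $1,\gamma,\dots,\gamma^{\ell-1}$ span the local subalgebra $\mathcal E=\kk[u+u^{-1}]$. This subalgebra contains $u^n+u^{-n}$ for every $n$. Put $v=u^{(\ell^2+1)/2}$, so that $v^2=u$. By Lemma \ref{congruence},
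\[
N_r=v^{d+1}(v^{-1}-v)\prod_{\pi\mid r}\big(v^{\deg(\pi)}+v^{-\deg(\pi)}\big),
\]
and the product over $\pi$ is a unit of $\mathcal E$. So the elements $\gamma^sN_r$ with $0\leq s<\ell$ span $v^{d+1}(v-v^{-1})\mathcal E$.

Now $u^m-u^{d+1-m}=v^{d+1}(v^n-v^{-n})$ with $n=2m-d-1$. This lies in the span, because $v^n-v^{-n}$ is the product of $v-v^{-1}$ and a polynomial in $v+v^{-1}\in\mathcal E$. Thus the reduction of $\Lambda$ does not vanish on the span.
\end{proof}

\section{The proof of Theorem \ref{LO}}\label{sectionLO}

Let $e_k$ be the $k$-th elementary symmetric polynomial. The algebra in the next lemma is known from the cohomology of Springer varieties; see Khovanov \cite{Kho}. We include a proof of the bound, which is valid in every characteristic.

\begin{lemma}\label{ballot}
For any field $\kk$, the algebra
\[
C=\kk[X_1,\dots,X_M]\big/(X_1^2,\dots,X_M^2,e_1,\dots,e_M)
\]
has dimension at most $\binom M{\lfloor M/2\rfloor}$.
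\end{lemma}

\begin{proof}
In $C[T]$ we have $\prod_j(1+X_jT)=1$ and $(1+X_jT)(1-X_jT)=1$. So for every $U\subseteq\{1,\dots,M\}$,
\[
\prod_{j\in U}(1-X_jT)=\prod_{j\notin U}(1+X_jT).
\]
Comparing coefficients gives
\begin{equation}\label{partial}
e_k(X_j:j\in U)=0\qquad\text{if }k>M-|U| .
\end{equation}

The algebra $C$ is spanned by the monomials $X_S=\prod_{j\in S}X_j$. Let $S=\{s_1<s_2<\cdots\}$, and suppose that $s_k<2k$ for some $k$. Put $S_1=\{s_1,\dots,s_k\}$ and $U=S_1\cup\{j:s_k<j\leq M\}$. Then $M-|U|=s_k-k<k$, and $S_1$ consists of the $k$ smallest elements of $U$. Multiplying \eqref{partial} by $X_{S\setminus S_1}$ expresses $X_S$ through monomials $X_{S'}$ for which the sum of the elements of $S'$ is larger than that of $S$.

This process terminates, so $C$ is spanned by the $X_S$ with $s_k\geq2k$ for all $k$. These sets $S$ are the sets of down steps of the walks with $M$ steps $\pm1$ which start at $0$ and never become negative. By the reflection principle there are $\binom M{\lfloor M/2\rfloor}$ such walks.
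\end{proof}

\begin{proof}[Proof of Theorem \ref{LO}]
Let $Z$ be the set of solutions, which we may assume to be non-empty, and let $\kk=\cO/\lambda\cO$. Consider the $\cO$-algebra $B$ of functions $Z\to\cO$ generated by
\[
\xi_j(a)=\lambda a_j\quad(1\leq j\leq M)\qquad\text{and}\qquad\theta(a)=|a| .
\]
The $\xi_j$ separate the points of $Z$, so $B$ is a submodule of full rank in $\cO^Z$. Hence $B$ is free of rank $|Z|$, and $\overline B=B/\lambda B$ has dimension $|Z|$ over $\kk$.

We have $\xi_j^2=\lambda\xi_j$. Moreover, for $k\geq1$,
\[
e_k(\xi_1,\dots,\xi_M)=\lambda^k\binom\theta k=\frac{\lambda^k}{k!}\,\theta(\theta-1)\cdots(\theta-k+1).
\]
Since $v_\ell(k!)\leq(k-1)/(\ell-1)$, the number $\lambda^k/k!$ lies in $\lambda\cO$. So all the $\xi_j^2$ and all the $e_k(\xi_1,\dots,\xi_M)$ vanish in $\overline B$. Therefore $\overline B$ is a module over the algebra $C$ of Lemma \ref{ballot}, with $X_j$ acting as $\xi_j$.

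By the definition of $Z$, we have $\Phi(\xi_1,\dots,\xi_M,\theta)=0$ in $B$. The $\kk$-algebra $\overline B/(\xi_1,\dots,\xi_M)$ is thus generated by a root of a non-zero polynomial of degree $n$, and it has dimension at most $n$. The ideal $(X_1,\dots,X_M)$ of $C$ is nilpotent, so by Nakayama's lemma $\overline B$ is generated over $C$ by at most $n$ elements. It follows that $|Z|\leq n\dim C$, and Lemma \ref{ballot} finishes the proof.
\end{proof}

\section{The generating series on a cube}\label{cubes}

By a \emph{cube of dimension $M$} in $\cH_d$ we mean a family
\[
r_a=r_*\prod_{j=1}^Mb_{j,a_j}\in\cH_d,\qquad a\in\{0,1\}^M,
\]
where $r_*$ and the $b_{j,e}$ are monic and pairwise coprime, and the following conditions hold.
\begin{itemize}
\item[(i)] For $e\in\{0,1\}$, the polynomial $b_{j,e}$ is the product of two primes, whose degrees are congruent to $e$ and $-e$ modulo $\ell^2$.
\item[(ii)] If $j\neq k$, then $\legl\pi{\pi'}=1$ for all primes $\pi\mid b_{j,0}b_{j,1}$ and $\pi'\mid b_{k,0}b_{k,1}$.
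\end{itemize}

\begin{proposition}\label{formula}
For every cube there is a polynomial $g\in\cA[X_1,\dots,X_M]$ such that
\[
N_{r_a}=\gamma^{|a|}g(\lambda a_1,\dots,\lambda a_M)\quad\text{in }\cA,\qquad\text{for all }a\in\{0,1\}^M .
\]
\end{proposition}

\begin{proof}
Put $Q_j=b_{j,0}b_{j,1}$. Every $F\in\cM$ factors uniquely as $F_0F_1\cdots F_M$, where $F_j\mid Q_j^\infty$ for $j\geq1$ and $F_0$ is coprime to all the $Q_j$. When we apply \eqref{twisted} to this factorization, condition (ii) removes all the symbols which involve two different indices $j,k\geq1$. This gives
\[
\sum_{F\in\cM}G_\ell(r_a,F)u^{\deg(F)}=\sum_{F_0}G_\ell(r_*,F_0)u^{\deg(F_0)}\prod_{j=1}^ME_{j,a_j}(F_0),
\]
where
\[
E_{j,e}(F_0)=\overline{\legl{b_{j,e}}{F_0}}\sum_{F_j\mid Q_j^\infty}\legl{F_0}{F_j}^2G_\ell(r_*b_{j,e},F_j)u^{\deg(F_j)} .
\]
The residue symbols here are congruent to $1$ modulo $\lambda$. By Lemma \ref{congruence},
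\[
\frac{E_{j,e}(F_0)}{\beta(b_{j,e})}\equiv\prod_{\pi\mid Q_j}\big(1-u^{\deg(\pi)}\big)\pmod\lambda
\]
in $\cO[[u]]$, and the right-hand side does not depend on $e$. So, as a function of $e\in\{0,1\}$, the left-hand side has the form $A+\lambda eA'$ with $A,A'\in\cO[[u]]$. Multiplying over $j$, summing over $F_0$ and using \eqref{numerator}, we obtain
\begin{equation}\label{expansion}
\frac{N_{r_a}}{\prod_j\beta(b_{j,a_j})}=\sum_{T\subseteq\{1,\dots,M\}}g_T\prod_{j\in T}(\lambda a_j),
\end{equation}
with $g_T\in\cO[[u]]$ independent of $a$.

By M\"obius inversion, $\lambda^{|T|}g_T$ is an alternating sum of values of the left-hand side of \eqref{expansion}. Each $N_{r_a}$ is a polynomial, so the series $g_T\prod_j\beta(Q_j)\in\cO[[u]]$ is a polynomial as well. The $\beta(Q_j)$ are units in $\cA$. Hence each $g_T$ has a well-defined image in $\cA$, and \eqref{expansion} holds in $\cA$.

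By condition (i), we have $\beta(b_{j,0})\equiv4$ and $\beta(b_{j,1})\equiv4\gamma$ modulo $\lambda\cA$. So there are $y_j\in\cA$ with
\[
\beta(b_{j,e})=\beta(b_{j,0})\,\gamma^e\,(1+\lambda e\,y_j)\qquad\text{for }e\in\{0,1\}.
\]
Substituting this in \eqref{expansion} proves the proposition.
\end{proof}

\begin{corollary}\label{oncube}
If $\Lambda$ is admissible in degree $d$, then for every cube of dimension $M$ in $\cH_d$,
\[
\#\big\{a\in\{0,1\}^M:\ \Lambda(N_{r_a})=0\big\}\leq2\ell\binom M{\lfloor M/2\rfloor}.
\]
\end{corollary}

\begin{proof}
Take $g$ as in Proposition \ref{formula} and $\Gamma$ as in Lemma \ref{interpolation}. Let $\Phi$ be obtained by applying $\Lambda$ to the coefficients of $\Gamma(Y)g(X_1,\dots,X_M)$. Then
\[
\Lambda(N_{r_a})=\Phi(\lambda a_1,\dots,\lambda a_M,|a|).
\]
The reduction of $\Phi(0,\dots,0,Y)$ has degree less than $2\ell$. If $r$ is the vertex with $a=(0,\dots,0)$, then $\Phi(0,\dots,0,s)=\Lambda(\gamma^sN_r)$ for $0\leq s<\ell$. So the reduction is non-zero by Lemma \ref{span}, and Theorem \ref{LO} applies.
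\end{proof}

\section{From cubes to square-free polynomials}\label{covering}

\begin{proposition}\label{general}
Let $d\geq3$ and let $\Lambda$ be admissible in degree $d$. Then
\[
\frac{\#\{r\in\cH_d:\ \Lambda(N_r)=0\}}{|\cH_d|}\ll\frac1{\sqrt{\log\log d}},
\]
with an implied constant depending only on $\ell$.
\end{proposition}

\begin{proof}
All constants below depend only on $\ell$, and we may assume that $d$ is large. Choose $r\in\cH_d$ uniformly at random.

Consider the integers $j$ with $d^{1/4}\leq2^j\leq d^{1/2}$, and let $J\asymp\log d$ be their number. Let $\cQ_j$ be the set of primes with degree in $(2^j,2^{j+1}]$, and let $b_j$ be the product of the primes of $\cQ_j$ which divide $r$. Let $\mathcal D_j$ be the set of multiples of $\ell^2$ in $[\frac52\,2^j,\frac72\,2^j]$. For $D\in\mathcal D_j$ and $e\in\{0,1\}$, let $\cB_j^e(D)$ be the set of products of two distinct primes of $\cQ_j$ whose degrees have sum $D$ and are congruent to $e$ and $-e$ modulo $\ell^2$. There are $\asymp2^j$ choices for the two degrees, so the prime polynomial theorem gives
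\begin{equation}\label{blocks}
|\cB_j^e(D)|\asymp2^{-j}q^D .
\end{equation}
Put $\cB_j(D)=\cB_j^0(D)\cup\cB_j^1(D)$. We call $j$ \emph{active} if $b_j\in\cB_j(D)$ for some $D\in\mathcal D_j$.

\emph{Step 1. Many indices are active.} Let $\cQ$ be one of the sets $\cQ_j$ or the union of two of them. The square-free monic polynomials with no prime factor in $\cQ$ have generating series
\[
\frac{1-qw^2}{1-qw}\prod_{\pi\in\cQ}\big(1+w^{\deg(\pi)}\big)^{-1}.
\]
On the circle $|w|=q^{-1}(1+d^{-1/2})$ the product is $O(1)$, because $\deg(\pi)\leq2\sqrt d$ and $\sum_{\pi\in\cQ}|\pi|^{-1}\ll1$. By Cauchy's formula, for $n\geq d/2$ the number of such polynomials of degree $n$ is
\[
q^n(1-q^{-1})\prod_{\pi\in\cQ}\big(1+|\pi|^{-1}\big)^{-1}\,\big(1+O(1/d)\big).
\]
It follows that $j$ is active with probability $p_j+O(1/d)$, where
\[
p_j=\prod_{\pi\in\cQ_j}\big(1+|\pi|^{-1}\big)^{-1}\sum_{D\in\mathcal D_j}q^{-D}|\cB_j(D)|\asymp1
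\]
by \eqref{blocks}. It also follows that two distinct indices $j,k$ are both active with probability $p_jp_k+O(1/d)$. By Chebyshev's inequality, there is $c>0$ such that at least $cJ$ indices are active with probability $1-O(1/J)$.

We now condition on the set of active indices, which we assume to have at least $cJ$ elements. We also condition on the degrees $D_j=\deg(b_j)$ for active $j$, and on the quotient of $r$ by the product of these $b_j$. The $b_j$ with $j$ active are then independent, and $b_j$ is uniform in $\cB_j(D_j)$.

\emph{Step 2. Construction of a cube.} For each active $j$, choose a further element $b_j'\in\cB_j(D_j)$, uniformly and independently of everything else. Let
\[
M=\Big\lfloor\frac{\log J}{32\log\ell}\Big\rfloor\asymp\log\log d,
\]
and divide the active indices into $M$ groups, each of size $\gg J/M$. We go through the groups in order. From each of them we try to select the first index $j$ with the following two properties.
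\begin{itemize}
\item[(a)] One of $b_j,b_j'$ lies in $\cB_j^0(D_j)$ and the other lies in $\cB_j^1(D_j)$.
\item[(b)] We have $\legl\pi{\pi'}=1$ whenever $\pi\mid b_jb_j'$ and $\pi'\mid b_kb_k'$ for a previously selected $k$.
\end{itemize}

Condition on the polynomials in the earlier groups. Then (b) involves at most $4M$ distinct primes $\pi'$, of total degree at most $d$. By orthogonality and \eqref{weil}, in each degree $n\geq d^{1/4}$ a proportion $\gg\ell^{-4M}$ of the primes $\pi$ satisfy $\legl\pi{\pi'}=1$ for all these $\pi'$. Together with \eqref{blocks}, this shows that each index in the current group satisfies (a) and (b) with probability $\gg\ell^{-16M}\geq J^{-1/2}$. These events are independent. So, for some $c'>0$, the selection fails in some group with probability at most
\[
M\exp\big(-c'J^{1/2}/M\big)\ll1/J .
\]

\emph{Step 3. Conclusion.} The selection depends only on the unordered pairs $\{b_j,b_j'\}$. Condition on all these pairs, assuming that the selection succeeds, and on $b_j$ for every $j$ which was not selected. By symmetry, for the $M$ selected indices the polynomials $b_j$ are independent and uniform in their pairs. So $r$ is uniformly distributed on a cube of dimension $M$, by (a), (b) and reciprocity. By Corollary \ref{oncube}, the conditional probability that $\Lambda(N_r)=0$ is at most
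\[
2\ell\cdot2^{-M}\binom M{\lfloor M/2\rfloor}\ll M^{-1/2}.
\]
The total probability is therefore $\ll M^{-1/2}+1/J\ll(\log\log d)^{-1/2}$.
\end{proof}

\section{The proofs of Theorems \ref{central} and \ref{theta} and Corollary \ref{bias}}\label{proofs}

The numbers $P(r,i,x_0)$ and $P(r,i,x_1)$ lie in $K$. Given complex coefficients which are not all zero, we can apply a $K$-linear map $\C\to K$ which does not annihilate all of them. This can only enlarge the set of $r$ for which the linear combination vanishes. So we may assume that the coefficients lie in $K$.

For an element $N=\sum_{i=0}^{\ell-1}u^iP_i(u^\ell)$ of $\cA$, define
\[
\Lambda_i^0(N)=P_i(x_0),\qquad\Lambda_i^1(N)=P_i(x_1),\qquad\partial_i(N)=\frac{P_i(x_0)-P_i(x_1)}{x_0-x_1}.
\]
These are well-defined $\cO$-linear maps from $\cA$ to $\cO$. They vanish on $u^m$ unless $m\equiv i\pmod\ell$, and for every $n\in\Z$,
\begin{equation}\label{monomials}
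\Lambda_i^0(u^{i+\ell n})\equiv\Lambda_i^1(u^{i+\ell n})\equiv1,\qquad\partial_i(u^{i+\ell n})\equiv n\pmod\lambda .
\end{equation}

\begin{proof}[Proof of Theorem \ref{theta}]
We prove the second assertion, which implies the first by Lemma \ref{pole}. After scaling, the $c_i$ lie in $\cO$ and one of them is a unit. Let $\Lambda=\sum_{i\in I}c_i\Lambda_i^1$, so that $\Lambda(N_r)=\sum_{i\in I}c_i\rho(r,i)$. For $i\in I$ we have $i^*\notin I$, and \eqref{monomials} gives
\[
\Lambda(u^i-u^{d+1-i})\equiv c_i\pmod\lambda .
\]
So $\Lambda$ is admissible, and Proposition \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{central}]
By \eqref{values}, it is enough to consider a non-trivial linear combination of the $P(r,i,x_0)$. Put $\Delta_i=\partial_{i^*}-\kappa_i\partial_i$. For $r\in\cH_d$, Lemma \ref{pole} gives
\begin{align*}
P(r,i^*,x_0)&=\kappa_i\Lambda_i^0(N_r)+(x_0-x_1)\Delta_i(N_r)\qquad(i\in I),\\
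2P(r,i_0,x_0)&=(x_0-x_1)\Delta_{i_0}(N_r).
\end{align*}
Together with $P(r,i,x_0)=\Lambda_i^0(N_r)$ for $i\in I$, this is an invertible linear change of variables. So our combination is a non-zero constant multiple of $\Lambda(N_r)$, where
\[
\Lambda=\sum_{i\in I}\alpha_i\Lambda_i^0+\sum_{i\in I\cup\{i_0\}}\delta_i\Delta_i,
\]
the coefficients $\alpha_i,\delta_i$ lie in $\cO$, and at least one of them is a unit.

Write $d+1=i+i^*+\ell n_i$. For $m=i+\ell n$ we have $d+1-m=i^*+\ell(n_i-n)$. Since $\kappa_i\equiv-1\pmod\lambda$, it follows from \eqref{monomials} that, modulo $\lambda$,
\[
\Lambda(u^m-u^{d+1-m})\equiv
\begin{cases}
\alpha_i+\delta_i(2n-n_i)&\text{if }i\in I,\\
2\delta_{i_0}(2n-n_{i_0})&\text{if }i=i_0.
\end{cases}
\]
As $\ell$ is odd, this is non-zero for some $i$ and $n$. So $\Lambda$ is admissible, and Proposition \ref{general} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bias}]
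By \eqref{rational},
\[
\sum_{n\geq0}x^n\sum_{F\in\cM_{i+\ell n}}G_\ell(r,F)=P(r,i,x)\,\frac{1-q^\ell x}{1-q^{\ell+1}x}=P(r,i,x)\Big(\frac1q+\frac{1-q^{-1}}{1-q^{\ell+1}x}\Big).
\]
If $m=i+\ell n>d+1$, then $n$ exceeds the degree of $P(r,i,x)$, and therefore
\[
\sum_{F\in\cM_m}G_\ell(r,F)=(1-q^{-1})\,\rho(r,i)\,q^{(m-i)(1+1/\ell)} .
\]
The condition $2m\not\equiv d+1\pmod\ell$ means that $i\neq i_0$. We conclude by applying Theorem \ref{theta} to each of these $\ell-1$ classes.
\end{proof}

\end{document}
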